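\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\pE}{\widetilde{\mathbf{E}}}
\newcommand{\He}{\mathrm{He}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\low}{\mathrm{low}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\kp}{\mathsf{e}}

\title{Beyond Ellipsoid Fitting: Sharp Sum-of-Squares Thresholds\\ for Gaussian Random Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fitting an ellipsoid to $m$ Gaussian points in $\R^d$ is the degree-$2$ Sum-of-Squares (SoS) relaxation of fitting two parallel hyperplanes to them. We establish a sharp threshold at the next level. Degree-$4$ SoS certifies that the points are far, in mean square, from every pair of parallel hyperplanes at unit distance from the origin exactly when $m/d^2$ exceeds an explicit constant, approximately $0.0795$. More generally, for every $k\ge2$ we determine the limits of the best degree-$2k$ SoS upper and lower bounds on the empirical $2k$-th moments of $\Theta(d^k)$ Gaussian points. This gives the sharp threshold for $k$ ``parallel pancakes'' and an all-or-nothing transition for the SoS moment estimator in Non-Gaussian Component Analysis.
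\end{abstract}

\section{Introduction}

\subsection{Background}

Let $v_1,\dots,v_m$ be independent samples from $\mathcal N(0,I_d)$. We ask how large $m$ must be before a semidefinite program can certify that no unit vector $x$ comes close to solving
\begin{equation}\label{eq:pap}
(v_i\cdot x)^2=1,\qquad 1\le i\le m .
\end{equation}
This is the \emph{planted affine planes} system of~\cite{GJJPR}. Replacing $xx^\top$ by an arbitrary positive semidefinite matrix gives its degree-$2$ SoS relaxation, which asks for a centered ellipsoid through the points. Saunderson, Chandrasekaran, Parrilo and Willsky~\cite{SCPW,SPW} studied that problem and predicted a transition at $m\approx d^2/4$. Their prediction is now a theorem.

The refutation available above $d^2/4$ tolerates no constant error, because a sphere fits any polynomial number of Gaussian points up to error $o(1)$. Degree $4$ is the first level that can prove a lower bound on the squared error in~\eqref{eq:pap}. We determine when it does so.

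\paragraph{Motivation from Statistics and TCS}
The squared error in~\eqref{eq:pap} is governed by the empirical fourth moment in direction $x$. Certified bounds on empirical moments underlie SoS algorithms for robust estimation~\cite{KS17} and for the $2\to4$ norm~\cite{BBHKSZ}. They also give the natural estimator for Non-Gaussian Component Analysis (NGCA), where the data are Gaussian except in one hidden direction. The basic hard instances of NGCA are the parallel pancakes of~\cite{DKS}. These concentrate near the $k$ hyperplanes $\He_k(v\cdot x)=0$, where $\He_k$ is the monic Hermite polynomial. The case $k=2$ is~\eqref{eq:pap}. Tolerance to error matters here too, since noiseless instances can be solved from $O(d)$ samples by lattice reduction~\cite{DK,ZSWB}.

\paragraph{Prior Work}
At degree $2$, Kane and Diakonikolas~\cite{KD} and Potechin, Turner, Venkat and Wein~\cite{PTVW} fitted $d^2/\mathrm{polylog}(d)$ points. The logarithms were removed in~\cite{HKPX,TW,BMMP}. The constant $1/4$ was obtained for an approximate version in~\cite{BM}, and for the exact problem in~\cite{MW,CPTX,KS26}.

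At higher degree, the results we know of give orders of magnitude. Degree-$4$ SoS certifies a constant bound on fourth moments once $m=\Omega(d^2)$~\cite{BBHKSZ}. Ghosh et al.~\cite{GJJPR} proved SoS lower bounds for~\eqref{eq:pap} with $m\le d^{3/2-\eps}$. Diakonikolas, Karmalkar, Pang and Potechin~\cite{DKPP} proved SoS lower bounds for NGCA with $2k-1$ matching moments and $m\le d^{(1-\eps)k}$, under mild further conditions. Both lower bounds hold at growing degree. Hsieh and Kothari~\cite{HK} studied the tradeoff between degree and number of equations for systems with independent coefficients. To our knowledge, no sharp constant was known for Gaussian points at any degree above $2$.

\subsection{Our Results and Techniques}

A \emph{pseudo-expectation} of degree $2k$ is a linear functional $\pE$ on polynomials in $x\in\R^d$ of degree at most $2k$, with $\pE[1]=1$, $\pE[q^2]\ge0$ and $\pE[(\|x\|_2^2-1)q]=0$ whenever these expressions are defined. It is \emph{Boolean} if also $\pE[(x_a^2-1/d)q]=0$ for every coordinate $a$. Throughout, $k\ge2$ is fixed, all pseudo-expectations have degree $2k$, and
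\[
N=\binom dk,\qquad \frac mN\to p\in(0,\infty),\qquad \theta=2\Big/\binom{2k}{k}.
\]

\paragraph{Main Results}
Let $s$ have the semicircle law on $[-2,2]$. The equations
\begin{equation}\label{eq:pk}
(1-p^2)\,\E[(s+t)_+]=t,\qquad (1-p)^2\,\E[s(s+t)_+]=1-\theta
\end{equation}
have a unique solution $(p_k,t_k)\in(0,1)\times(0,2)$; see Lemma~\ref{lem:scalar}.

\begin{theorem}[Sharp Threshold]\label{thm:threshold}
Let $v_1,\dots,v_m\sim\mathcal N(0,I_d)$ be independent.
\begin{enumerate}
\item[(i)] If $p<p_k$, then for every $\eps>0$, with high probability there is a Boolean pseudo-expectation with $\pE[\He_k(v_i\cdot x)^2]\le\eps$ for every $i$.
\item[(ii)] If $p>p_k$, then there is $\eps>0$ such that, with high probability, every pseudo-expectation has $\frac1m\sum_i\pE[\He_k(v_i\cdot x)^2]\ge\eps$.
\end{enumerate}
\end{theorem}

Numerically $p_2\approx0.159$, so the degree-$4$ threshold for~\eqref{eq:pap} is $m\approx0.0795\,d^2$. For large $k$ we have $p_k\sim1/\binom{2k}k$. In comparison, the direct spectral certificate (the least eigenvalue of the empirical covariance of the degree-$k$ monomials) needs $p>1$.

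The theorem comes from a formula for the SoS value at every $p$. Let $z,s$ be freely independent self-adjoint variables with trace $\tau$, where $s$ is standard semicircular and $\sigma=p+\sqrt p\,z$ has the Marchenko--Pastur (free Poisson) law of rate $p$. Let $\mathcal E$ be the closure of the real self-adjoint polynomials in $z,s$ under the norm $|X|=\tau(X^2)^{1/2}$. The elements $1,z,s$ are orthonormal, and we write $X^\circ=X-\tau(X)-\tau(Xz)z$. Let $a_-$ and $a_+$ be the minimum and maximum of $\tau(Xz)$ over
\begin{equation}\label{eq:free}
\Big\{X\in\mathcal E:\ X\ge0,\quad \tau(X)=1,\quad \tau(Xs)\ge\sqrt{1-\theta}\,|X^\circ|\Big\}.
\end{equation}
Set $\kappa_\pm=k!\,a_\pm/\sqrt p$ and $\mu(x)=\frac1m\sum_i(v_i\cdot x)^{2k}-(2k-1)!!$.

\begin{theorem}[Exact SoS Value]\label{thm:value}
For independent $v_i\sim\mathcal N(0,I_d)$, we have in probability
\[
\min_{\pE}\pE[\mu]\to\kappa_-,\qquad \max_{\pE}\pE[\mu]\to\kappa_+ .
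\]
The limits are the same if $\pE$ is required to be Boolean.
\end{theorem}

\begin{theorem}[NGCA]\label{thm:ngca}
Let $y$ be subgaussian, with the first $2k-1$ moments of $\mathcal N(0,1)$ and with $\E[y^{2k}]=(2k-1)!!+\kappa$, where $\kappa\ne0$. Let the $v_i$ be independent, distributed as $y$ along a unit vector $u$ and as an independent standard Gaussian on $u^\perp$. Let $\pE$ maximize $\kappa\,\pE[\mu]$. Then, in probability:
\begin{enumerate}
\item[(i)] If $\kappa\notin[\kappa_-,\kappa_+]$, then $\pE[\mu]\to\kappa$ and $\pE[(u\cdot x)^2]\to1$.
\item[(ii)] If $\kappa\in[\kappa_-,\kappa_+]$, then $\pE[\mu]$ has the same limit as for Gaussian data. If $\kappa\in(\kappa_-,\kappa_+)$, then also $\pE[(u\cdot x)^2]\to0$.
\end{enumerate}
\end{theorem}

In case (i), the top eigenvector of $\pE[xx^\top]$ recovers $\pm u$ with vanishing error.

Our results have two limitations. First, Theorem~\ref{thm:threshold}(i) gives arbitrarily small constant error. For the exact equations we prove only that the threshold is at most $p_k$. Second, we treat the relaxation of degree $2k$, the lowest at which the objective is defined, and do not determine the constants at higher levels.

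\paragraph{Overview of Techniques}
Up to negligible terms, $\mu$ is a quadratic form in the multilinear monomials of degree $k$. Its $N\times N$ matrix is a multiple of a centered sample covariance matrix $Z$, whose limit is $z$. The difficulty absent at degree $2$ is that a monomial of degree $2k$ splits into two halves in $\binom{2k}k$ ways. A moment matrix must agree on all these splits. A certificate may distribute each coefficient among them freely.

We look for both objects among polynomials in the data indexed by highly connected graphs. An uncrossing argument shows that at most two splits of such a graph let it factor as a matrix product. This is the source of $\theta$. Averaging a product over all splits therefore keeps a $\theta$ fraction of it and turns the remainder into matrices that do not factor. We show that these behave, in operator norm, like semicircular variables free from $Z$.

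Now take a positive polynomial $P(z,s)$. We choose the matrix that represents $s$ recursively, so that the linear term of $P$ supplies the missing splits of its nonlinear terms. The last inequality in~\eqref{eq:free} keeps this recursion bounded. With a different constant, the same recursion cancels the nonlinear terms and produces certificates. The two conditions describe dual cones, so the resulting bounds match.

The matrix $Z$ already agrees on all splits, which is why $X^\circ$ omits the $z$ component. This feature of Gaussian points changes the answer. The heuristic that replaces the symmetry constraints by a random subspace containing the identity would put $X-1$ in place of $X^\circ$, and would wrongly predict about $0.054\,d^2$ for $k=2$.

\paragraph{Related Techniques}
Our recursion follows a scheme of Potechin and Xu~\cite{PX}, applied to ellipsoid fitting in~\cite{CPTX}: expand a nonnegative function in orthogonal polynomials, identify these with concatenated graph matrices, and correct the nonlinear terms by a semicircular matrix. Bounding random matrices through operators on polynomials is the approach of~\cite{BKNPW}. The last assertion of Lemma~\ref{lem:count} is a form of the graph matrix bound of~\cite{AMP}. What we add is the analysis of tensor symmetrization, the product rule for the graphs it generates, and the resulting pair of dual programs.

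\section{Preliminaries}

{\bf Notation.} We write $\|\cdot\|$ for the operator norm, $x^I=\prod_{a\in I}x_a$, and $\one_I$ for the basis vector indexed by $I$. The notation $\tO$ hides powers of $\log d$. Constants may depend on $k$, $p$ and any fixed polynomials or graphs. ``With high probability'' means with probability $1-o(1)$. If $q,q'$ are vectors of polynomials of degree at most $k$, then Cauchy--Schwarz gives
\begin{equation}\label{eq:cs}
|\pE[q^\top Xq']|\le\|X\|\,\big(\pE\|q\|_2^2\big)^{1/2}\big(\pE\|q'\|_2^2\big)^{1/2}.
\end{equation}

\paragraph{Operators on polynomials}
An \emph{edge} is a pair $e=(i,a)$ of a \emph{point} $i\in[m]$ and a \emph{coordinate} $a\in[d]$. Put $v_e=(v_i)_a$. For the Gaussian inner product, $\partial_e=\partial/\partial v_e$ has adjoint $\partial_e^*=v_e-\partial_e$, and
\begin{equation}\label{eq:ladder}
\partial_e\partial_{e'}^*=\partial_{e'}^*\partial_e+1_{e=e'},\qquad
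\He_r(v_e)=\sum_j\binom rj(\partial_e^*)^{r-j}\partial_e^{\,j}.
\end{equation}
The orthonormal Hermite basis is indexed by multisets $E$ of edges. In this basis $\partial_e^*$ creates a copy of $e$, and $\partial_e$ removes one (or gives $0$ if there is none). The coefficients are at most $\sqrt{|E|+1}$.

Our operators act on vector-valued polynomials and change the degree by $O(1)$. Let $\|T\|_\low$ be the norm of $T$ on polynomials of degree at most $c\log^2d$. All our estimates hold for every fixed $c$, so they pass to products and adjoints. We write $T\approx T'$ if $\|T-T'\|_\low\to0$.

\begin{fact}\label{fact:transfer}
Let $X$ be a matrix of size $d^{O(1)}$ whose entries are polynomials of bounded degree in the data. If multiplication by $X$ has $\|X\|_\low\le\lambda_d$, then $\|X\|\le(1+o(1))\lambda_d$ with high probability.
\end{fact}
\begin{proof}
Let $q=\lceil\log^2d\rceil$. Applying $(X^\top X)^q$ to the constant basis vectors gives $\E\,\tr(X^\top X)^{2q}\le d^{O(1)}\lambda_d^{4q}$. Now use Markov's inequality.
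\end{proof}

A \emph{pattern} is a fixed bipartite multigraph on abstract points and coordinates, with a left and a right set of coordinates, which may overlap. Points have weight $k$ and coordinates have weight $1$. Mark each edge as \emph{created} or \emph{removed}. A vertex is \emph{input-bound} if it is in the right set or meets a removed edge. It is \emph{output-bound} if it is in the left set or meets a created edge.

\begin{lemma}\label{lem:count}
Let $T$ be the sum, over injective labelings of a marked pattern and with deterministic coefficients $\tO(1)$, of
$\one_{\mathrm{left}}\one_{\mathrm{right}}^\top\prod_{\mathrm{created}}\partial_e^*\prod_{\mathrm{removed}}\partial_e$.
Let $\alpha$ and $\beta$ be the total weights of the vertices that are not input-bound and not output-bound, respectively. Then $\|T\|_\low=\tO(d^{(\alpha+\beta)/2})$.

Suppose also that every vertex outside the left and right sets meets an edge, and let $W$ be the total weight. Then $\alpha+\beta=W-\wt(\Sigma)$, where the set $\Sigma$ of vertices bound on both sides meets every path from left to right. Consequently, the matrix obtained by using $\He_r(v_e)$ for each edge of multiplicity $r$ has $\|\cdot\|_\low=\tO(d^{(W-\mathrm{sep})/2})$, where $\mathrm{sep}$ is the least weight of a set meeting all such paths.
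\end{lemma}
\begin{proof}
Fix an input basis vector. A labeling that does not kill it has $\tO(1)$ choices on the input-bound vertices and $O(d^\alpha)$ choices on the others. So the absolute column sums are $\tO(d^\alpha)$. Likewise the absolute row sums are $\tO(d^\beta)$, and Schur's test gives the first bound. Under the extra hypothesis, every vertex is bound on some side. The two ends of any edge are bound on a common side, so every path from left to right meets $\Sigma$. The last assertion follows from~\eqref{eq:ladder}.
\end{proof}

\paragraph{The free model}
We use standard facts about freeness from~\cite{NS}. Polynomials in $z,s$ have real coefficients, and a \emph{square} is a polynomial $Q^*Q$. For a word $w$ in the letters $z,s$, let $[w]$ be the product obtained by replacing each maximal run of length $j$ by the degree-$j$ orthonormal polynomial for the law of its letter. By freeness, the $[w]$ form an orthonormal basis of the polynomials. The adjoint reverses the word. The three-term recurrences of the two laws give, for letters $\ell,\ell'$,
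\begin{equation}\label{eq:wick}
\ell\,[\ell'w]=[\ell\ell'w]+1_{\ell=\ell'}[w]+p^{-1/2}\,1_{\ell=\ell'=z}[zw].
\end{equation}

The cone $\mathcal P$ of positive elements of $\mathcal E$ is self-dual, and squares are dense in it by functional calculus. For $0<\gamma<1$ let
\[
\mathcal K_\gamma=\{X\in\mathcal E:\tau(Xs)\ge\sqrt\gamma\,|X^\circ|\}.
\]
Its interior is given by the strict inequality and contains $2+s\in\mathcal P$. On the set~\eqref{eq:free} we have $|\tau(Xz)|\le\|z\|$ and $\tau(Xs)\le2$. This set is therefore closed, convex and bounded, so $a_\pm$ are attained. Taking $X=1$ shows that $a_-\le0\le a_+$.

The next lemma is the standard positivity of free second quantization, in the algebraic form we need.

\begin{lemma}\label{lem:noise}
For $0\le r\le1$, let $T_r$ multiply $[w]$ by $r^j$, where $j$ is the number of letters $s$ in $w$. Then $T_r$ maps every square to a finite sum of squares.
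\end{lemma}
\begin{proof}
Adjoin a third free variable $s'$, also standard semicircular, and put $\tilde s=rs+\sqrt{1-r^2}\,s'$. By~\eqref{eq:wick} and induction, substituting $\tilde s$ for $s$ in $[w]$ amounts to expanding the letters of $w$ multilinearly. Hence $T_rP=\mathsf E[P(z,\tilde s)]$, where the conditional expectation $\mathsf E$ onto the algebra of $z,s$ deletes the words containing $s'$.

Write $Q(z,\tilde s)=\sum_\pi[\pi]\,Q_\pi(z,s)$, where $\pi$ is empty or ends in $s'$. For every word $w$ in $z,s$ we have $[\pi][w]=[\pi w]$. This is orthogonal to $[\pi']$ unless $w$ is empty and $\pi=\pi'$. Thus $\mathsf E([\pi]^*[\pi'])=1_{\pi=\pi'}$, and $T_r(Q^*Q)=\sum_\pi Q_\pi^*Q_\pi$.
\end{proof}

\section{Proof of Main Results}

Section~\ref{sec:structure} reduces the problem to matrices and states the main proposition. Section~\ref{sec:ribbons} analyzes symmetrization, and Section~\ref{sec:norms} proves the operator norm bounds. These are combined in Section~\ref{sec:fixed}. Sections~\ref{sec:duality} to~\ref{sec:ngca} deduce the three theorems. The data are Gaussian until Section~\ref{sec:ngca}.

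\subsection{Proof Structure}\label{sec:structure}

Index $\R^N$ by the $k$-subsets of $[d]$. Let $\chi=(x^I)_I$, let $\Phi$ be the matrix with columns $\phi_i=(v_i^I)_I/\sqrt N$, and put
\[
S=\Phi\Phi^\top,\qquad Z_{I,J}=\frac{1_{I\cap J=\emptyset}}{\sqrt{mN}}\sum_iv_i^{I\cup J},\qquad H_j(x)=\frac1m\sum_i\He_{2j}(v_i\cdot x).
\]

\begin{lemma}\label{lem:reduce}
We have $S\approx p\,\Id+\sqrt{m/N}\,Z$. With high probability, uniformly over all pseudo-expectations,
\[
\pE[H_j]=o(1)\quad(1\le j<k),\qquad \pE[H_k]=(k!)^2\sqrt{N/m}\;\pE[\chi^\top Z\chi]+o(1).
\]
\end{lemma}
\begin{proof}
Consider a pattern with a single, non-isolated point. Suppose it has $t_0$ coordinates in both sets, $t_1\le k$ only on the left and $t_2\le k$ only on the right, with those of the last two kinds joined to the point. Then $\mathrm{sep}\ge t_0+\min(t_1,t_2)$. By Lemma~\ref{lem:count}, its matrix divided by $d^k$ has norm
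\begin{equation}\label{eq:star}
\tO\big(d^{(\max(t_1,t_2)-k)/2}\big).
\end{equation}
In the entries of $S$ with $I\cap J\ne\emptyset$, write $v_e^2=\He_2(v_e)+1$. The constant terms give $(m/N)\Id$, and the others are negligible by~\eqref{eq:star}. The entries with $I\cap J=\emptyset$ give $\sqrt{m/N}\,Z$.

Modulo $\|x\|_2^2-1$ we have, summing over multi-indices $\nu$,
\begin{equation}\label{eq:hermite}
\He_r(v\cdot x)=\sum_{|\nu|=r}\frac{r!}{\nu!}\,x^\nu\prod_a\He_{\nu_a}(v_a).
\end{equation}
Take $r=2j$ and group the terms by their list of nonzero exponents. Split $x^\nu$ into two monomials of degree $j$, dividing each exponent as evenly as possible. Each group contributes $q^\top Xq'$ to $H_j$, where $\|X\|$ is bounded by~\eqref{eq:star}. Also $\pE\|q\|_2^2,\pE\|q'\|_2^2\le1$, because these are partial sums in the expansion of $\|x\|_2^{2j}$ into squares. Finally, $\max(t_1,t_2)<k$ unless $j=k$ and $x^\nu$ is multilinear. That group gives the stated term.
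\end{proof}

Expanding $t^{2k}$ and $\He_k(t)^2$ in Hermite polynomials now gives
\begin{equation}\label{eq:objective}
\pE[\mu]=\pE[H_k]+o(1),\qquad \frac1m\sum_i\pE[\He_k(v_i\cdot x)^2]=k!+\pE[H_k]+o(1).
\end{equation}

We say that a symmetric matrix $G$ has \emph{moment type} if $G_{I,J}$ vanishes for $I\cap J\neq\emptyset$ and otherwise depends only on $I\cup J$. It has \emph{null type} if $\chi^\top G\chi$ is the zero polynomial. Note that $Z$ has moment type. The heart of the proof is the following.

\begin{proposition}\label{prop:main}
Let $\gamma\in\{\theta,1-\theta\}$, let $P$ be a square in the interior of $\mathcal K_\gamma$, and let $\delta>0$. There is a linear map $\mathcal M$ from polynomials in $z,s$ to random $N\times N$ matrices, with $\mathcal M(1)=\Id$ and $\mathcal M(z)=Z$, such that:
\begin{enumerate}
\item[(a)] For each polynomial $Q$, we have $\tr\,\mathcal M(Q)=N\tau(Q)$, $\mathcal M(zQ)\approx Z\mathcal M(Q)$ and $\mathcal M(Qz)\approx\mathcal M(Q)Z$. Moreover $\|\mathcal M(Q)\|_\low\le c(Q)+o(1)$, where $c(Q)$ does not depend on $P$ or $\delta$.
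\item[(b)] With high probability, $\mathcal M(P)\succeq-o(1)\Id$ and
\[
\|\mathcal M(P)-\tau(P)\Id-\tau(Pz)Z-G\|\le\delta
\]
for a matrix $G$ that has moment type if $\gamma=1-\theta$ and null type if $\gamma=\theta$.
\end{enumerate}
\end{proposition}

\subsection{Ribbons and Symmetrization}\label{sec:ribbons}

A \emph{diagram} is a set of edges, viewed as a graph without isolated vertices, that has the following properties.
\begin{itemize}
\item Every point has degree $2k$. Exactly $2k$ coordinates, the \emph{legs}, have degree $1$. All other coordinates, the \emph{links}, have degree $2$.
\item Every nonempty set $A$ of its points has $b(A)\ge2k$, where $b(A)$ counts the coordinates with exactly one neighbor in $A$.
\end{itemize}
If $(A,B)$ partitions the points into nonempty sets, then $b(A)+b(B)$ equals $2k$ plus twice the number of links between them. Hence
\begin{equation}\label{eq:links}
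\text{at least $k$ links join $A$ to $B$.}
\end{equation}

A \emph{ribbon} $R$ is a diagram whose legs are split into a left and a right $k$-set. Its transpose exchanges the two sets. If $R$ has $n(R)$ points, its weight is $2k\,n(R)+k$. A ribbon with one point is a \emph{star}.

Suppose the right set of $R_1$ is the left set of $R_2$, and they share no other vertex. Then their union $R_1\circ R_2$ is a ribbon, because $b(A_1\cup A_2)\ge b(A_1)+b(A_2)-2k$ for sets $A_j$ of points of $R_j$. Conversely, a \emph{cut} of $R$ is a partition $(A,B)$ of its points with all left legs at $A$, all right legs at $B$, and exactly $k$ links between $A$ and $B$. Cuts correspond to factorizations $R=R_1\circ R_2$. A ribbon is \emph{reducible} if it has a cut, and \emph{irreducible} otherwise.

\begin{lemma}\label{lem:uncross}
Every ribbon factors uniquely into irreducible ribbons. Among the $\binom{2k}k$ ribbons on a given diagram, either none is reducible, or exactly two are and these are transposes of each other.
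\end{lemma}
\begin{proof}
Let $(A,B)$ and $(A',B')$ be cuts of ribbons on the same diagram. If the four pairwise intersections were nonempty, their values of $b$ would sum to at least $8k$. But the legs contribute $2k$ to this sum, and the links contribute at most $2(k+k)$. So a part of one cut is contained in a part of the other. Both parts carry $k$ legs, so they carry the same legs. This proves the second assertion.

For two cuts of one ribbon, $A\cap A'$ and $B\cap B'$ are nonempty, so $A$ and $A'$ are nested. The points between two consecutive cuts form a set with $b\ge2k$. Therefore the two sets of $k$ links are disjoint and are the legs of a ribbon on those points. This ribbon is irreducible, since a cut of it would give a further cut of the whole. This proves the first assertion.
\end{proof}

A \emph{ribbon function} is a finitely supported real function on isomorphism classes of ribbons. In particular, it does not depend on $d$. It is \emph{symmetric} if it is invariant under transposition. With $\omega(R)=(mN)^{-n(R)/2}$, define
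\[
M(f)=\sum_Rf(R)\,\omega(R)\,\one_{\mathrm{left}(R)}\one_{\mathrm{right}(R)}^\top\prod_{e\in R}v_e,\qquad
\langle f,g\rangle=\lim_{d\to\infty}\frac1N\sum_Rf(R)g(R)\,\omega(R)^2 .
\]
A class with $n$ points contains $(c+o(1))m^nd^{k(n+1)}$ ribbons for some $c>0$. So the limit exists and is an inner product, whose norm we denote by $|f|$. Instead of dividing by $N$, we may sum over the ribbons with any one prescribed left set, or right set. The indicator $\star$ of the stars has $|\star|=1$ and $M(\star)=Z$. We write $f(\star)=\langle f,\star\rangle$ for the value of $f$ on stars.

Let $\mathcal I$ be the space of symmetric ribbon functions supported on irreducible ribbons. For $f_1,\dots,f_t\in\mathcal I$, let $f_1\circ\dots\circ f_t$ take the value $\prod_jf_j(R_j)$ on ribbons with irreducible factorization $R_1\circ\dots\circ R_t$, and vanish elsewhere. The empty product has matrix $\Id$ by convention. Products of different lengths are orthogonal. If we choose the factors one at a time, only a vanishing fraction of choices collide. Hence
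\begin{equation}\label{eq:tensor}
\langle f_1\circ\dots\circ f_t,\ g_1\circ\dots\circ g_t\rangle=\prod_j\langle f_j,g_j\rangle .
\end{equation}

Let $\Pi f(R)$ be the average of $f$ over all ribbons with the same diagram as $R$. Then $\Pi$ is an orthogonal projection. For symmetric $g$, the matrix $M(g)$ has moment type if $\Pi g=g$, and null type if $\Pi g=0$.

\begin{lemma}\label{lem:sym}
Let $f$ be symmetric and supported on reducible ribbons. Define $Uf$ by
\[
\Pi f=\theta f+\sqrt{\theta(1-\theta)}\;Uf .
\]
Then $Uf\in\mathcal I$, $Uf(\star)=0$ and $|Uf|=|f|$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:uncross}, $\Pi f=\theta f$ on reducible ribbons. Both functions vanish on stars. Finally, $|\Pi f|^2=\langle\Pi f,f\rangle=\theta|f|^2$, so $|\Pi f-\theta f|^2=\theta(1-\theta)|f|^2$.
\end{proof}

\subsection{Operator Norm Bounds}\label{sec:norms}

We show that the matrices $M(f)$ obey the recurrence~\eqref{eq:wick} in operator norm.

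\begin{lemma}\label{lem:product}
Let $f,f_1,\dots,f_t\in\mathcal I$ and $h=f_2\circ\dots\circ f_t$. Then
\[
M(f)M(f_1\circ h)\approx M(f\circ f_1\circ h)+\langle f,f_1\rangle M(h)+p^{-1/2}f(\star)f_1(\star)M(\star\circ h).
\]
Moreover $\|M(f_1\circ h)\|_\low\le c_{t,p}\prod_j|f_j|+o(1)$. If $f(\star)=0$, then $\|M(f)\|_\low\le2|f|+o(1)$.
\end{lemma}

Let $C(f)$ be obtained from $M(f)$ by replacing each $v_e$ by $\partial_e^*$. For symmetric $f$, its adjoint $C(f)^*$ is obtained by replacing each $v_e$ by $\partial_e$. Let $\Lambda$ be the self-adjoint operator obtained from $Z$ by creating the left edges and removing the right edges of each star.

\begin{claim}\label{clm:cuntz}
For $f,g\in\mathcal I$,
\[
C(f)^*C(g)\approx\langle f,g\rangle\Id,\qquad \Lambda C(g)\approx p^{-1/2}g(\star)C(\star),\qquad \Lambda^2\approx p^{-1/2}\Lambda .
\]
Also $\|C(f)\|_\low\le|f|+o(1)$ and $\|\Lambda\|_\low\le p^{-1/2}+o(1)$.
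\end{claim}
\begin{proof}
Write $\partial_E=\prod_{e\in E}\partial_e$. The first product is a sum over irreducible ribbons $R,R'$ with a common left set $I$ and with right sets $J,J'$. By~\eqref{eq:ladder}, such a pair contributes
\[
f(R)g(R')\,\omega(R)\omega(R')\,\one_J\one_{J'}^\top\sum_{\Omega\subseteq R\cap R'}\partial^*_{R'\setminus\Omega}\,\partial_{R\setminus\Omega}.
\]
The terms with $R=R'=\Omega$ sum to $(\langle f,g\rangle+o(1))\Id$. We apply Lemma~\ref{lem:count} to each other isomorphism type of $(R,R',\Omega)$. Every vertex that is not input-bound lies in $R'$ and outside $J'$, so $\alpha\le2k\,n(R')$. Likewise $\beta\le2k\,n(R)$. Since $\omega(R)=\Theta(d^{-kn(R)})$, the type is negligible unless both bounds are attained. In that case:
\begin{quote}
every vertex of $R'$ that meets $R\setminus\Omega$ lies in $J'$, and every vertex of $R$ that meets $R'\setminus\Omega$ lies in $J$.
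\end{quote}
It follows that $\Omega$ consists of all edges at the set $A$ of common points, and that all of $I$ is attached to $A$. Suppose the set $B$ of remaining points of $R$ is nonempty. The links between $A$ and $B$ lie in $J'$, so there are exactly $k$ of them by~\eqref{eq:links}. Since $b(B)\ge2k$, all right legs of $R$ are attached to $B$. Then $(A,B)$ is a cut, a contradiction. So $R=\Omega$, and likewise $R'=\Omega$. This proves the first relation and the bound on $C(f)$.

In $\Lambda C(g)$, the star has a point $i$, a left set $I_0$, and the right set $I=\mathrm{left}(R')$. Commute the removal of the edges $\{i\}\times I$ past the creation of $R'$. All vertices outside $I$ are output-bound, so $\beta\le k$. The vertices that are not input-bound lie in $I_0$, or in $R'$ outside $J'$, so $\alpha\le k+2k\,n(R')$. The normalization is $\Theta(d^{-k-kn(R')})$. If some edge of $\{i\}\times I$ is not canceled, then a vertex of $I$ is input-bound and the term is negligible.

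Otherwise $i$ carries all left legs of $R'$. Then $R'$ is a star, since by~\eqref{eq:links} separating $i$ from any further points would give a cut. There are $(1+o(1))N$ choices of $I$. After summing over them, the terms with $I_0\cap J'\ne\emptyset$ are negligible by Lemma~\ref{lem:count}. The others give $(1+o(1))\sqrt{N/m}\,g(\star)C(\star)$.

In $\Lambda^2$, let $I$ be the middle set. We have $\alpha,\beta\le2k$, and the normalization is $\Theta(d^{-2k})$. An uncanceled edge at $I$ again lowers $\alpha$. The fully canceled terms give $(1+o(1))\sqrt{N/m}\,\Lambda$, plus negligible terms in which the two outer sets meet. As $\Lambda$ is self-adjoint and preserves degree, this gives both its norm bound and the third relation.
\end{proof}

\begin{claim}\label{clm:normal}
With $C_j=C(f_j)$,
\[
M(f_1\circ\dots\circ f_t)\approx\sum_{j=0}^tC_1\cdots C_j\,C_{j+1}^*\cdots C_t^*+\sum_{j=1}^tf_j(\star)\,C_1\cdots C_{j-1}\,\Lambda\,C_{j+1}^*\cdots C_t^* .
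\]
\end{claim}
\begin{proof}
Expand each $v_e$ as $\partial_e^*+\partial_e$. By Lemma~\ref{lem:count}, a marking of a ribbon contributes norm $\tO(d^{(k-\wt(\Sigma))/2})$. We list the markings with $\wt(\Sigma)\le k$.

Suppose $\Sigma$ contains no point. Then the points split into a set $A$ with all edges created and a set $B$ with all edges removed. The set $\Sigma$ consists of the links between $A$ and $B$, the right legs at $A$, and the left legs at $B$. By~\eqref{eq:links} its weight is at least $k$. Equality holds exactly when $A$ or $B$ is empty, or $(A,B)$ is a cut.

Otherwise $\Sigma=\{i\}$ for a point $i$. The other points split into $A$ and $B$ as before. Each link has two edges of the same mark, the edges at left legs are created, and those at right legs are removed. If $i$ has $r$ created edges, then $b(A\cup\{i\})=3k-r$ and $b(B\cup\{i\})=k+r$. Hence $r=k$. By~\eqref{eq:links}, $(A\cup\{i\},B)$ is a cut unless $B$ is empty, and $(A,B\cup\{i\})$ is a cut unless $A$ is empty. So $i$ forms a star factor, marked as in $\Lambda$.

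These markings give the two sums in the claim, except that the operator products also allow different factors to share extra vertices. The vertices of $\Sigma$ belong to a single factor, so they remain distinct. Any extra identification thus involves a vertex outside $\Sigma$, and lowers $\alpha+\beta$ by at least $1$. Such terms are negligible.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:product}]
The norm bounds follow from the two claims. Put $D=C_2^*\cdots C_t^*$ and $X=M(f_1\circ h)$. Claim~\ref{clm:normal} gives
\[
M(f)\approx C(f)+C(f)^*+f(\star)\Lambda,\qquad X\approx C_1M(h)+f_1(\star)\Lambda D+C_1^*D .
\]
With $c=p^{-1/2}f(\star)f_1(\star)$, Claim~\ref{clm:cuntz} gives
\begin{align*}
C(f)^*X&\approx\langle f,f_1\rangle M(h)+c\,C(\star)^*D+C(f)^*C_1^*D,\\
f(\star)\Lambda X&\approx c\,C(\star)M(h)+c\,\Lambda D+f(\star)\Lambda C_1^*D .
\end{align*}
By Claim~\ref{clm:normal}, the three terms containing $c$ sum to $cM(\star\circ h)$. The last terms of the two lines, together with $C(f)X$, sum to $M(f\circ f_1\circ h)$.
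\end{proof}

\subsection{The Recursion: Proof of Proposition~\ref{prop:main}}\label{sec:fixed}

Let $\mathcal B=\{\xi\in\mathcal I:\xi(\star)=0,\ |\xi|\le1\}$. For $\xi\in\mathcal B$, define $Q\mapsto Q_\xi$ linearly, sending $[w]$ to the $\circ$-product in which $z$ becomes $\star$ and $s$ becomes $\xi$. We take $\mathcal M(Q)=M(Q_\xi)$, with $\xi$ to be chosen. Note that $\mathcal M(Q^*)=\mathcal M(Q)^\top$.

Part (a) holds for every $\xi\in\mathcal B$. The trace identity holds because nonempty words give matrices with zero diagonal. The other assertions follow from Lemma~\ref{lem:product} and~\eqref{eq:wick}.

Positivity also holds for every $\xi\in\mathcal B$. Write $\xi=r\hat\xi$ with $0\le r\le1$ and a unit vector $\hat\xi\in\mathcal B$. Let $\widehat{\mathcal M}$ be the map defined by $\hat\xi$. Since $\star$ and $\hat\xi$ are orthonormal, Lemma~\ref{lem:product}, \eqref{eq:wick} and induction give $\widehat{\mathcal M}(QQ')\approx\widehat{\mathcal M}(Q)\widehat{\mathcal M}(Q')$. By Lemma~\ref{lem:noise},
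\[
\mathcal M(P)=\widehat{\mathcal M}(T_rP)\approx\sum_\pi\widehat{\mathcal M}(Q_\pi)^\top\widehat{\mathcal M}(Q_\pi)\succeq0 .
\]
Fact~\ref{fact:transfer} turns this into the first assertion of (b).

It remains to choose $\xi$. Write $P=\tau(P)+\tau(Pz)z+\eta s+F$, where $F$ involves only words of length at least $2$. Put
\[
c=\sqrt{\frac{1-\theta}{\theta}}\ \text{ if }\gamma=1-\theta,\qquad c=-\sqrt{\frac{\theta}{1-\theta}}\ \text{ if }\gamma=\theta .
\]
The hypothesis is $\eta>\sqrt{\gamma(\eta^2+|F|^2)}$, which gives $\eta>|c|\,|F|$. The function $F_\xi$ is symmetric and supported on reducible ribbons, and $|F_\xi|\le|F|$ by~\eqref{eq:tensor}. So by Lemma~\ref{lem:sym},
\[
\Psi(\xi)=(c/\eta)\,UF_\xi
\]
maps $\mathcal B$ into itself. By~\eqref{eq:tensor} it is Lipschitz, so it extends to the completion of $\mathcal B$.

The values of $\Psi(\xi)$ on ribbons with $j$ points depend only on the values of $\xi$ on ribbons with fewer points. Let $\xi_1=0$, and let $\xi_j$ be the restriction of $\Psi(\xi_{j-1})$ to ribbons with at most $j$ points. By induction, $\xi_j\in\mathcal B$, and $\xi_j$ agrees with $\xi_{j-1}$ on ribbons with fewer than $j$ points. The increments are therefore orthogonal, and the sequence converges in the completion. Its limit is a fixed point of $\Psi$. Hence $|\Psi(\xi_j)-\xi_j|\to0$.

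Fix $\xi=\xi_j$ with $2\eta|\Psi(\xi)-\xi|<\delta$, and put $g=F_\xi+cUF_\xi$. By Lemma~\ref{lem:sym}, $g=\Pi F_\xi/\theta$ in the first case and $g=(F_\xi-\Pi F_\xi)/(1-\theta)$ in the second. So $G=M(g)$ has the required type. Finally,
\[
\mathcal M(P)-\tau(P)\Id-\tau(Pz)Z-G=\eta\,M(\xi-\Psi(\xi)).
\]
By Lemma~\ref{lem:product} and Fact~\ref{fact:transfer}, this has norm at most $\delta$ with high probability. \qed

\subsection{Duality: Proof of Theorem~\ref{thm:value}}\label{sec:duality}

\paragraph{Pseudo-expectations}
Let $P$ be a square in the interior of $\mathcal K_{1-\theta}$ with $\tau(P)=1$. Apply Proposition~\ref{prop:main} and put
\[
Y=\Id+\frac{\tau(Pz)Z+G}{1+2\delta}.
\]
With high probability,
\begin{equation}\label{eq:Y}
0\preceq(1+2\delta)Y\preceq\mathcal M(P)+3\delta\,\Id .
\end{equation}
Define $\pE[1]=1$, $\pE[x^A]=0$ for $0<|A|<2k$, and $\pE[x^{I\cup J}]=d^{-k}Y_{I,J}$ for disjoint $k$-sets $I,J$. This is well defined because $Y-\Id$ has moment type. Extend $\pE$ using $x_a^2=1/d$. Its moment matrix on the monomials $d^{|A|/2}x^A$ with $|A|\le k$ is the direct sum of an identity matrix and $Y$. So $\pE$ is a Boolean pseudo-expectation.

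By part (a) of the proposition, $N^{-1}\tr(Z\mathcal M(P))\to\tau(Pz)$ and $\|Z\|=O(1)$. Since $\tr Z=0$, part (b) gives
\[
\pE[\chi^\top Z\chi]=d^{-k}\tr(ZY)=\tau(Pz)/k!+O(\delta)+o(1).
\]
Every element of~\eqref{eq:free} is a limit of such $P$: add a small multiple of $2+s$, approximate by a square, and normalize. By Lemma~\ref{lem:reduce} and~\eqref{eq:objective}, Boolean pseudo-expectations therefore come arbitrarily close to both $\kappa_-$ and $\kappa_+$.

\paragraph{Certificates}
Fix a sign and let $\lambda=\pm a_\pm\ge0$. By definition, $\lambda\mp z$ lies in the dual cone of $\mathcal P\cap\mathcal K_{1-\theta}$. Since $\mathcal P$ meets the interior of $\mathcal K_{1-\theta}$, this dual cone is the sum of the two individual dual cones. The dual of a circular cone has the complementary angle. So the dual of $\mathcal K_{1-\theta}$ is $\{X\in\mathcal K_\theta:X=X^\circ\}$. Thus $\lambda\mp z-X\ge0$ for some such $X$. Applying the automorphism $s\mapsto-s$ gives $X'\in\mathcal P\cap\mathcal K_\theta$ with $\tau(X')=\lambda$ and $\tau(X'z)=\mp1$.

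Perturb and rescale as before. We get a square $P$ in the interior of $\mathcal K_\theta$ with $\tau(P)\le\lambda+\delta$ and $\tau(Pz)=\mp1$. By Proposition~\ref{prop:main}, with high probability $(\lambda+3\delta)\Id\mp Z+G\succeq0$ for some $G$ of null type. Since $\|x\|_2^{2k}-k!\,\|\chi\|_2^2$ is a sum of squares, we conclude that
\begin{equation}\label{eq:cert}
(\lambda+3\delta)\|x\|_2^{2k}\mp k!\,\chi^\top Z\chi\quad\text{is a sum of squares.}
\end{equation}
By Lemma~\ref{lem:reduce} and~\eqref{eq:objective}, every pseudo-expectation has $\pm\pE[\mu]\le\pm\kappa_\pm+O(\delta)+o(1)$. As $\delta$ is arbitrary, the theorem follows. \qed

\subsection{The Threshold: Proof of Theorem~\ref{thm:threshold}}

For a function $f$ of a standard semicircular variable $s$, put $\|f\|_{(p)}^2=\mathbf{Var}[f]+p^2(\E f)^2$.

\begin{lemma}\label{lem:scalar}
The system~\eqref{eq:pk} has a unique solution in $(0,1)\times(0,2)$. Consider the inequality
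\begin{equation}\label{eq:scalar}
(1-p)\,\E[sf]\ge\sqrt{1-\theta}\;\|f\|_{(p)} .
\end{equation}
If $p<p_k$, it holds strictly for $f_*=(s+t_k)_+$. If $p_k<p<1$, it fails for every nonzero $f\ge0$ in $L^2$.
\end{lemma}
\begin{proof}
The first equation gives $p^2=1-1/\E(1+s/t)_+$, which decreases strictly from $1$ to $0$ on $(0,2)$. The quantity $\E[s(s+t)_+]$ increases from $1/2$ to $1$. So the second equation gives an increasing function $p(t)<1$ that is positive at $t=2$. The two curves cross exactly once.

Take $p=p_k$. For $f\ge0$, the first equation shows that the inner product associated with $\|\cdot\|_{(p)}$ satisfies
\[
\langle f,f_*\rangle_{(p)}=\E[f(f_*-t_k)]\ge\E[sf],
\]
with equality for $f=f_*$. The second equation then gives $\|f_*\|_{(p)}=\sqrt{1-\theta}/(1-p)$. By Cauchy--Schwarz, the left side of~\eqref{eq:scalar} is at most the right side, with equality for $f_*$. Both assertions follow, since $\|f\|_{(p)}/(1-p)$ is strictly increasing in $p$.
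\end{proof}

The second equation in~\eqref{eq:pk} gives $p_k\le1-\sqrt{1-\theta}$. Testing~\eqref{eq:scalar} with $f=2+s$ gives $p_k\ge\theta/2-O(\theta^2)$. This proves the asymptotics stated in the introduction.

Let $\kp$ be the projection onto the kernel of $\sigma$. It is zero for $p\ge1$. For $p<1$ we have $\tau(\kp)=1-p$, and $0$ is isolated in the spectrum of $\sigma$. By free compression~\cite{NS}, $s_0=\kp s\kp/\sqrt{1-p}$ is standard semicircular in the compressed algebra with trace $\tau/(1-p)$. If $X=\kp X\kp$, then $\tau(Xz)=-\sqrt p\,\tau(X)$, and so $|X^\circ|^2=\tau(X^2)-(1+p)\tau(X)^2$. For $X=f(s_0)$ in the compressed algebra, this gives
\[
\tau(Xs)=(1-p)^{3/2}\,\E[sf],\qquad |X^\circ|^2=(1-p)\|f\|_{(p)}^2 .
\]
Thus $X\in\mathcal K_{1-\theta}$ exactly when~\eqref{eq:scalar} holds.

\paragraph{Part (ii)}
Since $\sigma\ge0$, we have $a_-\ge-\sqrt p$. Suppose equality holds, and let $X$ be a minimizer. Then $\tau(X\sigma)=0$, so $X=\kp X\kp$ and $p<1$. Take the conditional expectation of $X$ onto the functions of $s_0$. This preserves positivity, $\tau(X)$ and $\tau(Xs)$, and does not increase $\tau(X^2)$. We obtain a nonzero $f\ge0$ satisfying~\eqref{eq:scalar}, so $p\le p_k$. Hence $p>p_k$ implies $\kappa_->-k!$. By Theorem~\ref{thm:value} and~\eqref{eq:objective}, any $\eps<k!+\kappa_-$ works.

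\paragraph{Part (i)}
Let $p<p_k$. Approximate $\sqrt{f_*}$ uniformly by a polynomial, and approximate $\kp$ in norm by a polynomial in $\sigma$. This gives a square $Q$ such that $\kp Q\kp$ lies in the interior of $\mathcal K_{1-\theta}$ and, after rescaling, has trace $1$.

Fix a constant $L$ such that $\|\sigma\|\le L$ and, with high probability, $\|S\|\le L$. Let $\rho(t)=(1-t/L)^n$. As $n\to\infty$, we have $\rho(\sigma)\to\kp$ in norm and $\zeta_n:=\max_{[0,L]}t\rho(t)^2\to0$. So for large $n$, the square $\rho(\sigma)Q\rho(\sigma)$ lies in the interior of $\mathcal K_{1-\theta}$ and has trace $\tau_n\ge1/2$. Let $P$ be this square divided by $\tau_n$, and construct $Y$ and $\pE$ as in Section~\ref{sec:duality}.

Proposition~\ref{prop:main}(a) and Lemma~\ref{lem:reduce} give $\mathcal M(P)\approx\rho(S)\mathcal M(Q)\rho(S)/\tau_n$. Also $\|\rho(S)\Phi\|^2\le\zeta_n$. By~\eqref{eq:Y}, with high probability
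\[
\max_i\phi_i^\top Y\phi_i\le\|\Phi^\top Y\Phi\|\le2c(Q)\zeta_n+3\delta L+o(1).
\]
Since $c(Q)$ does not depend on $n$ or $\delta$, we can make this arbitrarily small.

By~\eqref{eq:hermite}, $\He_k(v_i\cdot x)=k!\sqrt N\,\phi_i\cdot\chi+r_i(x)$, where $r_i$ collects the terms that are not multilinear. On the cube $\{\pm d^{-1/2}\}^d$, the polynomial $r_i$ has degree less than $k$. The block form of the moment matrix therefore gives
\[
\pE[\He_k(v_i\cdot x)^2]\le k!\,\phi_i^\top Y\phi_i+\E_x[r_i(x)^2],
\]
with $x$ uniform on the cube. For each such $x$, $r_i(x)$ is a sum of $O(d^{k-1})$ orthogonal polynomials in $v_i$, each with second moment $O(d^{-k})$. By Gaussian hypercontractivity and Minkowski's inequality, $\E_x[r_i^2]$ has $L^q$ norm $O_q(1/d)$ for every fixed $q$. Taking $q>k$ and a union bound shows that $\max_i\E_x[r_i^2]=o(1)$ with high probability. \qed

\subsection{The Planted Model: Proof of Theorem~\ref{thm:ngca}}\label{sec:ngca}

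By rotation invariance, let $u$ be the first basis vector. Write $x=(x_1,x')$ and $y_i=(v_i)_1$. Let $Z',S',\chi'$ be defined from the other $d-1$ coordinates. We condition on the $y_i$, which are all $\tO(1)$ with high probability. We claim that, uniformly in $\pE$,
\begin{equation}\label{eq:planted}
\pE[\mu]=\kappa\,\pE[x_1^{2k}]+(k!)^2p^{-1/2}\,\pE[\chi'^\top Z'\chi']+o(1).
\end{equation}
Expand each $H_j$ by~\eqref{eq:hermite}. By the law of large numbers, the coefficient of $x_1^{2j}$ tends to $0$ for $j<k$ and to $\kappa$ for $j=k$. In the other terms, treat $\He_{\nu_1}(y_i)$ as a coefficient and split $x^\nu$ evenly as before. By~\eqref{eq:star}, only the multilinear terms of degree $2k$ survive. Those without $x_1$ give the second term of~\eqref{eq:planted}. Those with $x_1$ give a constant multiple of
\[
\sum_{|I|=k-1}x_1x^Iq_I(x'),\qquad q_I=\frac1m\sum_iy_iv_i^I\sum_{|J|=k,\ J\cap I=\emptyset}v_i^Jx^J,
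\]
where all sets avoid the first coordinate. As is usual for tensors of odd order~\cite{HSS}, we apply~\eqref{eq:cs}. It then suffices to show that $\pE\sum_Iq_I^2=o(1)$.

Expand the square over pairs $(i,J)$ and $(i',J')$. The terms with $i=i'$ contribute at most $\tO(d^{k-1}m^{-2}N\|S'\|)=\tO(1/d)$. The terms with $i\ne i'$ and $|J\cap J'|=r$ form a pattern of weight $5k-1-r$ with coefficients $\tO(d^{-2k})$. By Lemma~\ref{lem:count}, they are negligible if $x^Jx^{J'}$ can be split into halves so that $\mathrm{sep}\ge k$. A separating set of weight less than $k$ contains no point, and there are two cases.
\begin{itemize}
\item If $r\ge1$, use the sides $J$ and $J'$. A separating set of coordinates contains $J$, or $J'$, or $I\cup(J\cap J')$. Each has size at least $k$.
\item If $r=0$, exchange one element of $J$ with one of $J'$ to form the sides. A separating set of fewer than $k$ coordinates must equal $I$. But after deleting $I$, the point $i$ still joins the two sides.
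\end{itemize}
This proves~\eqref{eq:planted}.

Suppose $\kappa>0$, and let $t=\pE[x_1^2]$. Modulo the sphere constraint, $x_1^2-x_1^{2k}$ and $\|x'\|_2^2-\|x'\|_2^{2k}$ are sums of squares of degree $2k$. So~\eqref{eq:planted}, together with~\eqref{eq:cert} applied to $x'$, gives
\[
\pE[\mu]\le t\kappa+(1-t)\kappa_++o(1).
\]
The point $x=u$ attains $\kappa+o(1)$. The pseudo-expectations of Theorem~\ref{thm:value} on $x_1=0$ attain $\kappa_++o(1)$. Hence the maximum tends to $\max(\kappa,\kappa_+)$. A maximizer must have $t\to1$ if $\kappa>\kappa_+$, and $t\to0$ if $\kappa<\kappa_+$. The case $\kappa<0$ is the same, with $\kappa_-$ in place of $\kappa_+$ and the inequalities reversed. \qed

\end{document}
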